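\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\ASI}{\textnormal{ASI}}
\newcommand{\asi}{\textnormal{asi}}
\DeclareMathOperator{\mis}{miss}

\title{Optimal Edge Colorings, Local Recoloring, and ASI Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an ASI algorithm which edge colors any bounded degree multigraph using $\max\{\Delta+1,\chi'\}$ colors. This bound is best possible, and improves a theorem of Qian and Weilacher. As a result, the Goldberg--Seymour theorem holds, with no extra colors, for Baire measurable colorings, for computable colorings of highly computable multigraphs, and for Borel colorings when the asymptotic separation index is finite. Along the way we give a self-contained proof of a local form of the Goldberg--Seymour theorem.
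\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the number of colors needed to edge color an infinite multigraph when the coloring has to be definable. Our multigraphs $G$ are loopless and have finite maximum degree $\Delta(G)$. The edge chromatic number is $\chi'(G)$, and $B(X,d)$ is the radius $d$ ball around $X$. Here are the settings we have in mind:

\begin{definition}
Let $G$ be a multigraph.
\begin{enumerate}
\item $G$ is \textit{Borel} if $V(G)$ is a Polish space and the edge multiplicity function is Borel. We then write $\chi'_B(G)$, $\chi'_{BM}(G)$, and $\chi'_\mu(G)$ for the least number of colors in a proper edge coloring which is Borel, Baire measurable, and $\mu$-measurable respectively.
\item $G$ is \textit{highly computable} if its vertex set, edge multiplicities, and degrees are computable.
\end{enumerate}
\end{definition}

Qian and Weilacher \cite{QW} introduced \textit{ASI-$s$ algorithms}, recalled in Section \ref{sec:asi}, in order to treat these settings simultaneously. Building on work of Kierstead \cite{Kie81}, they showed that such an algorithm can edge color multigraphs of edge multiplicity at most $p$ with $\chi'+ps$ colors. Taking $s=1$ gives the bound $\chi'+p$ in the Baire measurable, hyperfinite measurable, and highly computable settings. We determine the right number of colors, which turns out to involve neither $p$ nor $s$:

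\begin{theorem}\label{thm:main}
Let $k\geq 1$ and $s\in\omega$. Let $\Gamma$ be the class of $k$-edge colorable multigraphs of maximum degree less than $k$, and $\Pi$ the problem of proper $k$-edge coloring. Then $(\Pi,\Gamma)\in\ASI_c(s)$.
\end{theorem}

\begin{cor}\label{cor:main}
Let $G$ be a multigraph and $k=\max\{\Delta(G)+1,\chi'(G)\}$.
\begin{enumerate}
\item If $G$ is Borel, then $\chi'_{BM}(G)\leq k$.
\item If $G$ is Borel and $\mu$-hyperfinite for a Borel probability measure $\mu$, then $\chi'_\mu(G)\leq k$.
\item If $G$ is highly computable, it has a computable proper $k$-edge coloring.
\item If $G$ is Borel and $\asi(G)<\infty$, then $\chi'_B(G)\leq k$.
\end{enumerate}
\end{cor}

So in each of these settings, definability costs nothing when $\chi'>\Delta$, and at most one color when $\chi'=\Delta$. That color is sometimes needed; see Proposition \ref{prop:sharp}. In particular, Vizing's bound $\Delta+p$, Shannon's bound $\lfloor 3\Delta/2\rfloor$, and the Goldberg--Seymour bound all hold unchanged. The case of simple graphs answers the Baire measurable and computable $\Delta+1$ questions recorded in \cite{QW}.

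Some earlier results apply to more special classes. Bowen and Weilacher \cite{BW} obtained $\chi'_B\leq\Delta+\asi$ for bipartite graphs. For simple graphs, Bernshteyn and Weilacher \cite{BeW} obtained $(1+o(1))\Delta$ when $\asi<\infty$, and Bernshteyn and Dhawan \cite{BD} obtained $\Delta+1$ under subexponential growth. For measures, Vizing's bound is due to Greb\'ik and Pikhurko \cite{GP} (invariant measures) and Greb\'ik \cite{Gre} (arbitrary measures, simple graphs), and Shannon's bound to Bernshteyn, Bowen, and Weilacher \cite{BBW}. Our bound is stronger than these, but they do not need the hyperfiniteness assumed in (2).

The main ingredient, proved in Section \ref{sec:local}, is a local form of the Goldberg--Seymour theorem: if all Kempe chains of a partial coloring are finite, one more edge can be colored by changing finitely many colors. The Goldberg--Seymour theorem itself is due to Chen, Jing, and Zang \cite{CJZ}; see also \cite{Jing,CHYZ}. Its statement does not let us keep a prescribed coloring outside a finite set, so we give a complete proof of what we need, based on their method. In Section \ref{sec:edge} we show that an ASI algorithm can color all but a very sparse set of edges while keeping every Kempe chain short, after which the remaining edges can be colored locally. Section \ref{sec:questions} lists what is left open.

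\section{ASI Algorithms}\label{sec:asi}

\subsection{Basic Definitions}

We use the message passing description from \cite[Section 3.1]{QW}.

\begin{definition}
An \textit{ASI-$s$ witness} of \textit{scale} $R$ for $G$ is a partition $U_0,\ldots,U_s$ of $V(G)$ such that, for each $i$, joining the points of $U_i$ at distance at most $R$ produces only finite components. We call these components \textit{cells}, and call two cells neighbors if they are within distance $R$.

An \textit{ASI-$s$ algorithm} is given $G$, a linear order on $V(G)$, and a witness of some constant scale. For a constant number of stages, each cell computes and exchanges messages with its neighbors, and then it outputs its part of the coloring. The class $\ASI_c(s)$ consists of the pairs $(\Pi,\Gamma)$ for which a computable such algorithm solves the problem $\Pi$ on every $G\in\Gamma$.
\end{definition}

For Borel $G$, the asymptotic separation index $\asi(G)$ of \cite{CJMST} is the least $s$ for which there are Borel ASI-$s$ witnesses of all scales. Corollary \ref{cor:main} is immediate from Theorem \ref{thm:main} and the following:

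\begin{theorem}[{\cite[Theorems 2.9, 2.10, and 2.13]{QW}}]\label{thm:transfer}
Let $(\Pi,\Gamma)\in\ASI_c(s)$ with $s\geq1$, and $G\in\Gamma$. If $G$ is highly computable, $\Pi$ has a computable solution on $G$. If $G$ is Borel, $\Pi$ has a Baire measurable solution, a $\mu$-measurable solution whenever $G$ is $\mu$-hyperfinite, and a Borel solution if $\asi(G)\leq s$.
\end{theorem}

\subsection{Sweeps and Quotients}\label{subsec:sweep}

Our algorithms are sequences of \textit{sweeps}. In a sweep, $U_0,\ldots,U_s$ take turns, and in the turn of $U_i$ each cell $C\subset U_i$ inspects and modifies the data in the finite set $B(C,d)$, for a constant $d$. When a cell needs a finite object known to exist, it searches for the least one. A sweep takes a constant number of stages. We choose the scale last, so the sets $B(C,d)$ for different cells in the same $U_i$ may be assumed to be further apart than any given constant.

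We may also run one algorithm inside another. Suppose we have computed $H$ from $G$ by contracting disjoint connected sets of size at most $N$ and deleting some edges. Identify each contracted set with its least vertex. Adjacent vertices of $H$ are then within distance $2N$ in $G$, so a witness of scale $2NR$ for $G$ restricts to one of scale $R$ for $H$. Each cell of $H$ lies in a cell of $G$, and neighboring cells lie in equal or neighboring cells. Thus we can simulate any ASI-$s$ algorithm on $H$.

Call a set of vertices \textit{$t$-separated} if its points are pairwise at distance more than $t$. Haxell's theorem \cite{Hax} says that if the vertices of a finite graph of maximum degree at most $b\geq1$ are partitioned into classes of size at least $2b$, then some independent set meets every class. When $\Delta(G)<k$, balls of radius $t$ have at most $k^t$ vertices, so we get:

\begin{lemma}\label{lem:haxell}
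Let $\Delta(G)<k$. From finitely many disjoint finite sets, each of size at least $2k^t$, we can choose one element each so that the chosen elements which are vertices of $G$ form a $t$-separated set.
\end{lemma}

\section{Local Recoloring}\label{sec:local}

\subsection{Basic Definitions}

For a set $S$ of vertices, $\|S\|$ is the number of edges \textit{inside} $S$, that is, with both endpoints in $S$, and $\partial S$ is the set of edges with exactly one endpoint in $S$. An \textit{odd set} is a finite set of vertices of odd size.

\begin{definition}
$G$ is \textit{$k$-feasible} if $\Delta(G)<k$ and $\|S\|\leq k(|S|-1)/2$ for every odd set $S$.
\end{definition}

The multigraphs in Theorem \ref{thm:main} are clearly $k$-feasible. Our colors are $0,\ldots,k-1$. In a proper partial edge coloring, an \textit{$(a,b)$-chain}, or Kempe chain, is a component of the spanning subgraph formed by the edges of two colors $a\neq b$. To \textit{flip} it is to exchange $a$ and $b$ on it. The goal of this section is:

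\begin{theorem}\label{thm:local}
Let $G$ be $k$-feasible, $e$ an edge of $G$, and $\sigma$ a proper $k$-edge coloring of $G-e$ all of whose chains are finite. Then $G$ has a proper $k$-edge coloring which differs from $\sigma$ on only finitely many edges.
\end{theorem}

The strategy is that of \cite{CJZ}. From there we take stable colorings, interchangeability, series and parallel extensions, closures of maximum size, and the device of reserving two colors for each special color. Lemma \ref{lem:tree} follows Tashkinov's induction \cite{Tas}, and the descent in Lemma \ref{lem:hull} is as in \cite{CHYZ}. Two things allow a short proof. One is the notion of a frame, which lets us forget how a set was built. The other is a rule for choosing defective colors which, together with a recoloring of the inside of the set, replaces the revisiting extensions of \cite{CJZ}.

Suppose the theorem fails for $G$, $e$, and $\sigma$, and let $x,y$ be the endpoints of $e$. Let $\Phi$ be the set of proper $k$-edge colorings of $G-e$ which, after some permutation of the colors, differ from $\sigma$ on finitely many edges. Until the proof is complete, ``coloring'' means a member of $\Phi$. All chains of all colorings are finite, so $\Phi$ is closed under flips.

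Given a coloring $\varphi$, let $\mis(v)=\mis_\varphi(v)$ be the set of colors missing at $v$, and $\mis(T)=\bigcup_{v\in T}\mis(v)$. Every vertex misses a color. The vertices $x$ and $y$ miss at least two each, and by assumption they never miss a common color.

A set $T$ is \textit{elementary} if no two of its vertices miss a common color; this forces $|T|\leq k$. A color \textit{leaves} $T$ if it appears on $\partial T$, and is \textit{defective} if it appears there more than once. $T$ is \textit{closed} if no color in $\mis(T)$ leaves it. If $T$ is finite and neither $a$ nor $b$ leaves it, we can \textit{swap $a$ and $b$ outside $T$}, i.e., on all edges with no endpoint in $T$, and the result is in $\Phi$.

An \textit{$(a,b)$-path} is an $(a,b)$-chain which is a path, possibly a single vertex. It has exactly two \textit{ends}, by which we mean pairs $(v,c)$ with $v$ on the path and $c\in\{a,b\}\cap\mis(v)$. A \textit{ray} of $T$ is a subpath of an $(a,b)$-path which runs from a vertex of $T$, its \textit{exit}, to an end outside $T$, and has no other vertex in $T$. For finite $T$,
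\begin{equation}\label{eq:count}
2\cdot\#\{(a,b)\text{-paths meeting }T\}=\#\{\text{ends in }T\}+\#\{\text{rays of }T\}.
\end{equation}
So this number depends only on the missing sets on $T$ and the colors of the edges not inside $T$. A color $a\in\mis(T)$ is \textit{interchangeable} for $T$ if, for every $b\neq a$, exactly one $(a,b)$-path meets $T$.

\subsection{Frames}

\begin{definition}
A \textit{frame} consists of:
\begin{itemize}
\item a finite set $W\ni x$ and a nonempty family $\F\subset\Phi$ whose members have the same missing set at each vertex of $W$, with $0\in\mis(x)$;
\item a set $D$ of \textit{special} colors, disjoint from $\mis(W)$, and two \textit{partners} in $\mis(W)\setminus\{0\}$ for each special color, all $2|D|$ of them distinct;
\item optionally, a vertex outside $W$, called the \textit{seed}.
\end{itemize}
A pair of colors is \textit{legal} if neither is special, or one is a partner of the other. We require:
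\begin{enumerate}
\item[(F1)] A coloring which agrees with a member of $\F$ on all edges incident with $W$ is in $\F$.
\item[(F2)] $\F$ is closed under flipping $(a,b)$-paths with no end in $W$, for legal $\{a,b\}$.
\item[(F3)] In each member of $\F$: $W$ is elementary; $0$ is interchangeable for $W$; for distinct $a,b\in\mis(W)$ some $(a,b)$-path has both ends in $W$; and the seed misses no color in $\mis(W)$.
\item[(F4)] Either $|\mis(W)|\geq 2|D|+3$, or $W=\{x\}$ and $D=\emptyset$.
\end{enumerate}
\end{definition}

Fix a frame and a coloring in $\F$. A color is \textit{usable} for $T\supset W$ if it is in $\mis(T)$ and is not a partner of a special color outside $\mis(T)$. Note that usable colors stay usable as $T$ grows, and that $0$ and all colors in $\mis(T)\setminus\mis(W)$ are usable.

A \textit{tree} is a sequence of distinct vertices $y_1,\ldots,y_n\notin W$ and edges $e_1,\ldots,e_n$ such that, writing $T_i=W\cup\{y_1,\ldots,y_i\}$, each $e_i$ joins $y_i$ to $T_{i-1}$ and has a color usable for $T_{i-1}$. As an exception, $y_1$ may be the seed, with $e_1$ omitted.

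\begin{lemma}\label{lem:tree}
For every coloring in $\F$ and every tree, $T_n$ is elementary.
\end{lemma}

\begin{proof}
The \textit{trunk} of a tree is the least $m\geq0$ such that $e_{i+1}$ is incident with $y_i$ whenever $m<i<n$. Among all colorings and trees, take a counterexample with $m$ minimal, and then with $n$ minimal. Initial segments have trunk at most $m$, so $T_{n-1}$ is elementary and $y_n$ misses a color in $\mis(T_{n-1})$. By (F3),
\begin{equation}\label{eq:avoid}
\text{for $c\in\mis(W)\setminus\{0\}$, a $(0,c)$-path with an end outside $W$ avoids $W$.}
\end{equation}

Suppose $n=1$, so $y_1$ misses some $a\in\mis(W)$. Then $y_1$ is not the seed, and $e_1$ has a color $c\in\mis(W)$. If $0\notin\{a,c\}$, flip the $(0,a)$-path at $y_1$ and replace $a$ by $0$. Now the $(a,c)$-path at $y_1$ contains $e_1$, contradicting \eqref{eq:avoid}. So $n\geq2$.

Call a color \textit{spare at $i$} if it is usable for $T_i$ and absent from $e_1,\ldots,e_i$. Any color usable for $T_i$ but not for $T_{i-1}$ is spare at $i$. Each $y_i$ with $i<n$ makes a new non-special color usable, namely a color it misses or a partner of that color. By (F4), then,
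\begin{equation}\label{eq:spare}
\parbox{0.8\textwidth}{for $0\leq i<j\leq n$, at least $3-(j-i)$ non-special colors are usable for $T_i$ and absent from $e_1,\ldots,e_j$.}
\end{equation}
(If $W=\{x\}$ we may start with only two colors, but then $e_1$ is necessarily omitted.)

\textit{Step 1: Trading.} Let $i<n$, let $\{a,b\}\subset\mis(T_i)$ be legal, and suppose $y_n$ misses $a$. Suppose also that $a$ and $b$ are both spare at $i$, or both absent from the whole tree.

We claim the two ends in $T_{n-1}$ belong to the same $(a,b)$-path. If both are in $W$, this is (F3). Otherwise let $y_j$, $j\leq i$, carry the later one. If the claim fails, the path at $y_j$ has its other end outside $T_{n-1}$. Flipping it, by (F2), leaves $y_1,\ldots,y_j$ a tree and makes $T_j$ non-elementary, contradicting minimality.

So the $(a,b)$-path at $y_n$ has no end in $T_{n-1}$, and we may flip it. The missing sets on $T_{n-1}$ and the colors of $e_1,\ldots,e_i$ do not change, our tree is still a tree, and now $y_n$ misses $b$. Thus we again have a minimal counterexample. We call this \textit{trading $a$ for $b$}. It changes the color of $e_n$ only if that color was $b$, in which case it becomes $a$.

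\textit{Step 2: Without changing the color of $e_n$, we can make $y_n$ miss a color usable for $W$.} Let $a\in\mis(y_n)\cap\mis(T_{n-1})$. If $a$ is special, it becomes usable at the same time as its partners, so we can trade it for either of them. So assume $a$ is not special. If $a$ is not usable for $T_{n-1}$, it is absent from the tree, and we trade it for a color given by \eqref{eq:spare} with $(i,j)=(n-1,n)$. Now let $i$ be least with $a$ usable for $T_i$. If $i>0$, trade $a$ for a non-special color which is usable for $T_{i-1}$ and spare at $i$, and repeat. Every one of these trades offers at least two choices, so we can always avoid the color of $e_n$.

\textit{Step 3: We can make $y_n$ miss a non-special color $a$ which is usable for $T_{\max(m-1,0)}$ and absent from $e_1,\ldots,e_{m+1}$.} By Step 2, $y_n$ misses some $c$ usable for $W$. Choose $a$ by \eqref{eq:spare}, and assume $a\neq c$.

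If $m\geq1$, the $(a,c)$-path at $y_n$ avoids $T_m$. Otherwise follow it from $y_n$ to its first vertex $w\in T_m$, and append this piece, reversed, to $T_m$ if $w=y_m$ and to $T_{m-1}$ if not. This gives a non-elementary tree of trunk less than $m$. So we flip this path. If $m=0$, we instead pass from $c$ to $0$ and from $0$ to $a$, by flipping at most two paths at $y_n$, which avoid $W$ by \eqref{eq:avoid}.

In both cases the flipped paths avoid $T_m$ and use two colors usable for $T_m$. Hence they have no end in $T_{n-1}$, the tree remains a tree, and $e_1,\ldots,e_{m+1}$ keep their colors.

\textit{Step 4: The case $n\geq m+2$.} Suppose $m<i<n$ and $y_n$ misses a non-special color spare at $i$. Step 3 gives this for $i=m+1$. Pick $b\in\mis(y_i)$. Then $b$, and its partners if it is special, are spare at $i$. So by trading, through a partner if necessary, we make $y_n$ miss $b$.

Suppose $i<n-1$. The edge $e_{i+1}$ is incident with $y_i$, so it does not have color $b$, and $b$ is spare at $i+1$. If $b$ is special, trade it for a partner which is not on $e_{i+1}$. Either way we can move on to $i+1$.

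When $i=n-1$, recolor $e_n$ with $b$, as (F1) allows. The old color of $e_n$ is in $\mis(T_{n-2})$ and is now missing at $y_{n-1}$. This contradicts minimality.

\textit{Step 5: The case $n=m+1$.} Here $m\geq1$, and $e_n$ joins $y_n$ to $T_{m-1}$ by the definition of trunk. In this case Steps 2 and 3 do not change the color $c$ of $e_n$. Let $a$ be as in Step 3. If $c$ is not usable for $T_{m-1}$, it is spare at $m$. If it is also special, trade $a$ for a partner of $c$ and then that partner for $c$. Now $e_n$ has a non-special color, and we begin Step 5 again. If it is not special, trade $a$ for $c$, so that $e_n$ gets color $a$.

So we may assume the color of $e_n$ is usable for $T_{m-1}$. Apply Step 2 and delete $y_m$ from the tree. The result is a non-elementary tree of trunk less than $m$, a final contradiction.
\end{proof}

The \textit{hull} of the frame in a coloring is the least set $T$ containing $W$ and the seed such that no color usable for $T$ leaves $T$. It contains every tree, and is obtained by growing a tree, starting with the seed if there is one, for as long as possible. So it is finite and elementary.

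\begin{lemma}\label{lem:hull}
Let $T$ be the hull in a coloring from $\F$. Every $a\in\mis(T)$ which does not leave $T$ is interchangeable for $T$.
\end{lemma}

\begin{proof}
Suppose two $(a,b)$-paths meet $T$. By \eqref{eq:count}, we can select two rays if $b\in\mis(T)$, and three rays if not. Take a counterexample in which the selected rays have least total length. They begin with edges of color $b$, so their exits are distinct and $b$ is not usable. In particular, if $b\in\mis(T)$ then $b\in\mis(W)$. By swapping outside $T$ we can replace $a$ with any usable color, keeping the same rays.

If all the selected exits are in $W$, take $a=0$. We then have four ends on $(0,b)$-paths meeting $W$, contradicting (F3). So the last selected exit $v$, in a tree spanning $T$, is not in $W$. Take $a\in\mis(v)$. The ray from $v$ is now an entire $(a,b)$-path. Flip it, using (F1), and let $T'$ be the new hull.

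The tree up to $v$ is still a tree, so $T'$ contains all the selected exits. Now $v$ misses $b$, so $b\notin\mis(W)$ by Lemma \ref{lem:tree}. Hence we selected three rays, and $b$ is usable for $T'$. At least two $(a,b)$-paths meet $T'$. If $a$ were in $\mis(T')$, it would be usable, as $a\notin\mis(W)$. Then $T'$ would have no rays and only two ends, which is impossible.

So $a\notin\mis(T')$, and the far ends of our three rays are outside $T'$. Each of them therefore contains a ray of $T'$. The two unflipped ones have become shorter, since they begin with color $b$, which does not leave $T'$. With the roles of $a$ and $b$ reversed, this contradicts minimality.
\end{proof}

The \textit{closure} of the frame in a coloring is the least closed set containing $W$ and the seed. It is \textit{grown} from $W$ and the seed by adding one vertex at a time, each along an edge whose color is missing at an earlier vertex.

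\begin{prop}\label{prop:closure}
In every coloring from $\F$, the closure is elementary, and all of its missing colors are interchangeable for it.
\end{prop}

\begin{proof}
Let $T$ be the hull in $\varphi\in\F$. We use induction on $k-|T|$, over all frames. If $T$ is closed, the last two lemmas apply. If not, some partner $\varepsilon$ of a color in $D'=D\setminus\mis(T)$ leaves $T$. By (F4), there is a color $\varepsilon'\neq0$ usable for $T$.

We define a new frame on $T$, with no seed. Its family $\F'$ consists of the members of $\F$ which have hull $T$ and the same missing sets on $T$ as $\varphi$. Its special colors are those in $D'$, with their old partners, except that $\varepsilon'$ replaces $\varepsilon$. Conditions (F1) and (F4) are clear. In checking the others, ``usable'' means usable for $T$ in the old frame.

For (F3), Lemmas \ref{lem:tree} and \ref{lem:hull} cover everything except pairs $a,b\in\mis(T)$ with neither usable. Such a pair lies in $\mis(W)$, so the old (F3) applies. For (F2), consider a path with no end in $T$ whose colors are legal in the new frame. If one color is usable, the path avoids $T$ by Lemma \ref{lem:hull}. If neither is, the pair was legal in the old frame, and the flip changes neither the missing sets on $T$ nor the edges with usable colors. In both cases we stay in $\F'$.

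In $\varphi$, the new frame has the same closure. It has a larger hull, since $\varepsilon$ has become usable.
\end{proof}

\subsection{From Closed Sets to Larger Closed Sets}

For a coloring $\varphi$, a finite set $T$, and a set of colors $C\supset\mis_\varphi(T)$, let $\St(T,C,\varphi)$ consist of the colorings which have the same missing sets on $T$ as $\varphi$ and, for each $c\in C$, the same edges of color $c$ incident with $T$. Call this family \textit{rigid} if, in each of its members, $T$ is elementary and every color in $\mis(T)$ is interchangeable for $T$.

Suppose the family is rigid, $x\in T$, $0\in\mis(x)$, and (F4) holds with $D=C\setminus\mis(T)$. Then it is a frame on $T$, for any choice of partners. Only (F2) needs comment. A path with no end in $T$ which uses a color in $\mis(T)$ avoids $T$, and any other legal pair is disjoint from $C$.

The next lemma lets us turn a defective color into a missing one.

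\begin{lemma}\label{lem:parallel}
Let $T\ni x$ be closed in $\varphi$, and let $\St(T,C,\varphi)$ be rigid. Let $\delta\in C$ be defective, and let $X\subset T$ be the set of vertices incident with edges of color $\delta$ in $\partial T$. Suppose $\G=\St(W,C',\theta)$ is a frame, possibly with a seed, such that $C'\subset C$ and:
\begin{enumerate}
\item $\theta$ and $\varphi$ have the same missing sets on $T$, and agree on all edges incident with $T$, except for some edges inside $T$ on which both use colors from $C$.
\item The closure $U$ of $\G$ in $\theta$ has the maximum size among its closures in all members of $\G$.
\item $X\subset U\subset T$ and $X\not\subset W$.
\end{enumerate}
Fix a way of growing $U$. Let $v$ be the last vertex of $X$ to be added, $f\in\partial T$ its edge of color $\delta$, and $\alpha\in\mis_\varphi(v)$. Suppose the coloring $\tilde\varphi$ is obtained from a member of $\St(T,C,\varphi)$ by recoloring $f$ with $\alpha$.

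Then $\St(T,C,\tilde\varphi)$ is rigid, and each of its members can be turned into a member of $\St(T,C,\varphi)$ by flipping an $(\alpha,\delta)$-path.
\end{lemma}

\begin{proof}
Note that $v\notin W$ and $0\notin\{\alpha,\delta\}$. Fix $\psi\in\St(T,C,\tilde\varphi)$. Its missing sets on $T$ are those of $\varphi$, except that $v$ misses $\delta$ instead of $\alpha$. The only edge of $\partial T$ with a color from $\mis_\varphi(T)$ is $f$.

Let $\psi^*$ agree with $\theta$ on the edges inside $T$ which have colors in $C$, and with $\psi$ elsewhere. By (1), this does not change the set of colors at any vertex, so $\psi^*$ is a coloring with the same missing sets as $\psi$. For colors in $C$ and edges incident with $T$, it agrees with $\theta$ except on $f$. Hence $\psi^*\in\G$. Let $T^*$ be the closure of $\G$ in $\psi^*$, which is elementary by Proposition \ref{prop:closure}, and let $Y=T\cup T^*$.

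The edges used to grow $U$ have the same colors in $\psi^*$ as in $\theta$. So $T^*$ contains the part of $U$ up to $v$, and in particular $X$. As $v$ misses $\delta$, it also contains the outer endpoints of the remaining edges of color $\delta$ in $\partial T$, of which there is at least one. So $\delta$ does not leave $Y$, and $T^*\not\subset T$. If $\alpha$ were missing in $T^*$, we could grow all of $U$ within $T^*$, contradicting (2). Thus in $Y$, the color $\alpha$ is missing nowhere, $\delta$ only at $v$, and $0$ only at $x$.

Let $P$ be the $(\alpha,\delta)$-path from $v$ in $\psi^*$, and $w$ its last vertex in $Y$. We claim $w=v$. If not, then $w\in T^*\setminus T$, since the next edge of $P$ has color $\alpha$ and is not $f$. Pick $\beta\in\mis(w)$, so $\beta\notin\{0,\alpha,\delta\}$. The $(0,\beta)$-path from $x$ stays in $T^*$ and so ends at $w$. Therefore $\beta$ leaves $T$, and so $\beta\notin\mis_\varphi(T)$.

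Swap $\beta$ and $\delta$ outside $T^*$. The part of $P$ from $w$ onward is now an entire $(\alpha,\beta)$-path, disjoint from $T$. Flip it. The result is in $\G$ by (F1). We have changed no edge inside $T^*$ and no missing set on $T^*\setminus\{w\}$, so the new closure still contains $w$, which now misses $\alpha$. Since $\beta,\delta\notin\mis_\varphi(T)$ and $v\in T^*$, we have also not changed the edges used to grow $U$ or the missing sets on $U$. So the new closure contains $U\cup\{w\}$. This contradicts (2) and proves the claim.

Thus $P$ meets $T$ only in $v$. It is therefore an $(\alpha,\delta)$-path of $\psi$ as well, and flipping it there gives a member of $\St(T,C,\varphi)$.

It remains to show that only one $(a,b)$-path of $\psi$ meets $T$ when $a\in\mis_\psi(T)$. If $a,b\notin\{\alpha,\delta\}$, flip $P$ and use the rigidity of $\St(T,C,\varphi)$. If $a\neq\delta$ and $b=\alpha$, then $T$ has one end and at most one ray. For the pair $\{0,\delta\}$, the set $Y$ has two ends and no rays.

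This leaves the pairs $\{\delta,b\}$ with $b\neq0$. Let $\hat\psi$ come from $\psi$ by swapping $0$ and $\delta$ outside $Y$. Then $\hat\psi\in\St(T,C,\tilde\varphi)$, and the closure of $\G$ in $\hat\psi^*$ is again $T^*$. By \eqref{eq:count}, the number of $(\delta,b)$-paths of $\psi$ meeting $Y$ equals the number of $(0,b)$-paths of $\hat\psi^*$ meeting $Y$. Only one of the latter meets $T^*$, by Proposition \ref{prop:closure}. Only one meets $T$, by \eqref{eq:count} and the previous paragraph applied to $\hat\psi$. Both are the path at $x$, so the number is one.
\end{proof}

We are ready for the main result of the section.

\begin{proof}[Proof of Theorem \ref{thm:local}]
We construct frames $\F_n$, $n\in\omega$, of the form $\St(W_n,C_n,\cdot)$, with at most $n$ special colors. For each $n$ we choose $\varphi_n\in\F_n$ whose closure $T_n$ is as large as possible. We will have $W_{n+1}=T_n\subsetneq T_{n+1}$. This is a contradiction, since each $T_n$ is elementary.

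To start, take any coloring with $0\in\mis(x)$, and let $W_0=\{x\}$ and $C_0=\mis(x)$, with seed $y$. At step $n$ we will choose a color $\delta_n$ which is defective for $T_n$ in $\varphi_n$, and put
\[C_{n+1}=C_n\cup\mis_{\varphi_n}(T_n)\cup\{\delta_n\},\qquad \K_n=\St(T_n,C_{n+1},\varphi_n).\]
Each member of $\K_n$ is in $\F_n$ and has closure $T_n$, so $\K_n$ is rigid by Proposition \ref{prop:closure}. The step will be of one of two kinds:
\begin{itemize}
\item \textit{Series:} $\F_{n+1}=\K_n$, with a seed.
\item \textit{Parallel:} In $\F_{n+1}$, the color $\delta_n$ replaces some $\alpha_n\neq0$ among the missing colors of $T_n$. Each member of $\F_{n+1}$ has exactly one edge of color $\alpha_n$ in $\partial T_n$, and can be turned into a member of $\K_n$ by flipping an $(\alpha_n,\delta_n)$-path.
\end{itemize}
Either way $T_{n+1}\supsetneq T_n$, and the number of special colors grows by at most one. Each $T_n$ is odd, since color $0$ perfectly matches $T_n\setminus\{x\}$. As $x,y\in T_0$, we get $|T_n|\geq 2n+3$ and $|\mis(T_n)|\geq|T_n|+2\geq 2(n+1)+3$. So (F4) will hold for $\F_{n+1}$.

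We now carry out step $n$. Write $T=T_n$. In $\varphi_n$, every color which is not defective has exactly $(|T|-1)/2$ edges inside $T$. The edge $e$ is also inside $T$ and $G$ is $k$-feasible, so some color is defective. If some $\alpha_l$ with $l<n$ is defective, take the largest such $l$ and let $\delta_n=\alpha_l$. Otherwise let $l=-1$ and let $\delta_n$ be any defective color.

For $j\leq n$, let $\Sigma_j$ consist of the colors $\alpha_i,\delta_i$ from the parallel steps $i$ with $j\leq i<n$. Undoing these steps one at a time, we can turn $\varphi_n$, by flips using only colors in $\Sigma_j$, into a member of $\F_j$ with closure $T_j$.

No color in $\Sigma_{l+1}$ is defective. For the $\alpha_i$ this is the choice of $l$. Each $\delta_i$ is either still missing in $T$, or was lost later by being some $\alpha_{i'}$ with $i'>i$. In particular $\delta_n\notin\Sigma_{l+1}$. So if $l\geq0$, the edges of color $\delta_n=\alpha_l$ are the same in $\varphi_n$ as in a member of $\F_{l+1}$, and only one of them is in $\partial T_l$.

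Let $X\subset T$ be the set of vertices incident with edges of color $\delta_n$ in $\partial T$, and let $j$ be least with $X\subset T_j$. Since $|X|\geq2$, we have $j>l$ and $X\not\subset W_j$. Let $\varphi'\in\F_j$ have closure $T_j$ and be obtained from $\varphi_n$ by flips within $\Sigma=\Sigma_j$.

These flips preserve the set of edges with colors in $\Sigma$. So in $\varphi'$, as in $\varphi_n$, each color of $\Sigma$ has $(|T|-1)/2$ edges inside $T$. In both colorings, then, each color of $\Sigma$ occurs exactly once as either a missing color at a vertex of $T$ or the color of an edge of $\partial T$. Each vertex also misses equally many colors of $\Sigma$ in the two. Hence there is a permutation $\pi$ of $\Sigma$ such that $\theta=\pi\circ\varphi'$ agrees with $\varphi_n$ on $\partial T$ and has the same missing sets on $T$.

We have $0\notin\Sigma\subset C_{n+1}$. So the image of $\F_j$ under $\pi$ is a frame $\G=\St(W_j,\pi(C_j),\theta)$ which satisfies (1)--(3) of Lemma \ref{lem:parallel} for $\K_n$, with $U=T_j$. Let $v$ and $f$ be as in that lemma, and let $z$ be the other endpoint of $f$.

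If $z$ misses no color of $\mis(T)$ in any member of $\K_n$, we make a series step with seed $z$. Otherwise pick $\alpha_n\in\mis(v)$. After a swap outside $T$, some member of $\K_n$ has $\alpha_n$ missing at $z$. Recolor $f$ with $\alpha_n$ to get $\tilde\varphi$, and let $\F_{n+1}=\St(T,C_{n+1},\tilde\varphi)$, with no seed. By Lemma \ref{lem:parallel}, this is a frame and we have made a parallel step.
\end{proof}

We will use the theorem in two forms. The first is the Goldberg--Seymour theorem of \cite{CJZ}.

\begin{cor}\label{cor:local}
\leavevmode
\begin{enumerate}
\item Every finite $k$-feasible multigraph is $k$-edge colorable.
\item For all $k,\ell$ there is $\rho=\rho(k,\ell)$ such that the following holds. If in Theorem \ref{thm:local} all chains of $\sigma$ have at most $\ell$ vertices, and $x$ is an endpoint of $e$, then only edges inside $B(x,\rho)$ need to be changed.
\end{enumerate}
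\end{cor}

\begin{proof}
For (1), color the edges one at a time. For (2), suppose there is a counterexample for every $\rho$. There are finitely many isomorphism types of colored balls of each radius around $(x,e)$. So by K\H{o}nig's lemma there is a limit $(G,x,e,\sigma)$, each of whose balls occurs in counterexamples with arbitrarily large $\rho$. The limit is $k$-feasible and its chains have at most $\ell$ vertices. The finite recoloring given by Theorem \ref{thm:local} can then be copied to one of these counterexamples, a contradiction.
\end{proof}

\section{Edge Colorings}\label{sec:edge}

We prove Theorem \ref{thm:main} in a stronger form which is suited to induction on $k$.

\begin{theorem}\label{thm:edge}
For all $k\geq1$ and $s\in\omega$, there are $\ell\in\omega$ and a computable ASI-$s$ algorithm which, on any $k$-feasible multigraph, produces a proper $k$-edge coloring all of whose chains have at most $\ell$ vertices.
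\end{theorem}

As in \cite{Kie81,BW,QW}, we remove one matching at a time. Our matching lowers the maximum degree everywhere except at a sparse set of vertices, and Corollary \ref{cor:local} takes care of those. Below, ``compute'' means by a computable ASI-$s$ algorithm.

\subsection{Short Kempe Chains}

First, sparse changes keep chains short.

\begin{lemma}\label{lem:sparse}
Let $\varphi$ be a proper partial $k$-edge coloring of $H$, where $\Delta(H)<k$, and let $Z$ be $(2d+\ell)$-separated. For each $z\in Z$, suppose we are given a modification of $\varphi$ inside $B(z,d)$ which is again proper. Then making all the modifications at once gives a proper partial coloring $\varphi'$. If all $(a,b)$-chains of $\varphi$ have at most $\ell$ vertices, those of $\varphi'$ have at most $k^d\ell$.
\end{lemma}

\begin{proof}
The balls are disjoint, so $\varphi'$ is proper. No $(a,b)$-chain of $\varphi$ meets two of them. So each new chain is an old chain, or has all its vertices on the old chains meeting a single ball.
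\end{proof}

The next lemma moves a missing color along a path, in the manner of Kierstead \cite{Kie84}.

\begin{lemma}\label{lem:cut}
For all $k,s,\ell$ there is $\ell'$ such that the following holds. Given $H$ with $\Delta(H)<k$, and a proper partial $k$-edge coloring in which all $(a,b)$-chains with $a,b\neq0$ have at most $\ell$ vertices, we can compute one with the same domain in which all chains have at most $\ell'$ vertices.
\end{lemma}

\begin{proof}
We use one sweep for each $c=1,\ldots,k-1$ to shorten the $(0,c)$-chains. During this sweep, call a pair of colors \textit{finished} if it avoids $0$ or is $\{0,c'\}$ with $c'<c$. We maintain a constant bound, still called $\ell$, on the chains of finished pairs. It increases with each turn.

Let $x_1,\ldots,x_k$ be consecutive vertices of a $(0,c)$-chain, none of which misses $0$ or $c$. Two of them, $x_i$ and $x_j$ with $i<j$, miss a common color $a$. Suppose $j>i+1$. If $x_{i+1}$ does not miss $a$, choose a color $b$ that it misses and flip the $(a,b)$-path at $x_{i+1}$. Now $x_{i+1}$ misses $a$, and so does at least one of $x_i,x_j$, so we have a closer pair. After at most $k$ flips, two consecutive vertices miss $a$, and we give color $a$ to the edge of the chain between them. Call this a \textit{cut} at $x_1$.

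The only effect of a cut on the colors $0$ and $c$ is the loss of that edge. Each flip at most squares the bound on the size of chains avoiding color $0$. So a cut takes place inside $B(x_1,d)$, where $d=k+\ell^{2^k}$.

In the turn of $U_i$, let $t=2d+\ell$ and $\lambda=2k^t+k+2$. A \textit{segment} is a subpath of a $(0,c)$-chain with $\lambda$ vertices. Each cell $C\subset U_i$ chooses a maximal family of disjoint segments meeting $C$. Every segment has at least $2k^t$ possible starting points for a cut within it. By Lemma \ref{lem:haxell} we can choose these to be $t$-separated, and we make all the cuts. By Lemma \ref{lem:sparse}, the chains of finished pairs now have at most $k^d\ell$ vertices.

After this, no subpath of a $(0,c)$-chain with $4\lambda+1$ vertices has its middle vertex in $U_i$, since by maximality it would contain a whole chosen segment. This persists through the sweep, as the $(0,c)$-chains only lose edges. So at the end of the sweep they have bounded size.
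\end{proof}

\subsection{Odd Sets and Matchings}

Let $k\geq2$ and $L\geq1$ be integers, and write $r=k-1$ and $q=r+1/L$. The \textit{excess} of an odd set $S$ is
\[\operatorname{ex}(S)=\|S\|-q(|S|-1)/2.\]
Sets of positive excess obstruct the matching we want, so we contract them. Contracting odd sets is a classical technique in this subject; see for example \cite{Sey}.

\begin{lemma}\label{lem:contract}
Given a $k$-feasible $G$, we can compute disjoint connected odd sets of size at most $rL$ such that the multigraph $H$ obtained by contracting them, and deleting loops, satisfies:
\begin{enumerate}
\item $\Delta(H)\leq r$, and no odd set in $H$ has positive excess.
\item Every proper $k$-edge coloring of $H$ extends to one of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\|S\|\leq r|S|/2$, a set of positive excess has at most $rL$ vertices, and only finitely many positive values of the excess are possible. The same inequality shows that passing from an odd set to one of its odd components does not decrease the excess.

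Go through the positive values in decreasing order. For each, use a sweep to choose a maximal family of disjoint connected odd sets of that excess which avoid the sets chosen for earlier values. Then a chosen set has the maximum excess among all odd sets avoiding those chosen for earlier values.

For (1), a chosen set $S$ has $|\partial S|\leq r|S|-2\|S\|<r$. An odd set in $H$ corresponds to an odd set $T$ in $G$, and its excess is $\operatorname{ex}(T)$ minus the excesses of the chosen sets in $T$. If there are no such sets, then $\operatorname{ex}(T)\leq0$. Otherwise $\operatorname{ex}(T)$ is at most the excess of the earliest one.

For (2), fix a chosen $S$, and let $G_S$ be obtained from $G$ by identifying all vertices outside $S$ to one vertex $w$ and deleting loops. We claim $G_S$ is $k$-feasible. Only odd sets $T\cup\{w\}$, with $T\subset S$ of even size, need checking. Let $g$ and $h$ count the edges from $T$ to $S\setminus T$ and to $w$. As $\operatorname{ex}(S\setminus T)\leq\operatorname{ex}(S)$, we have $\|T\|+g\geq r|T|/2$. Also $2\|T\|+g+h\leq r|T|$. So $\|T\|+h\leq r|T|/2$, proving the claim.

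By Corollary \ref{cor:local}(1), $G_S$ has a proper $k$-edge coloring. The edges of $\partial S$ get distinct colors, as they do in $H$, so we can permute the colors to agree with the given coloring of $H$.
\end{proof}

By integrality, if $H$ satisfies (1) then
\begin{equation}\label{eq:small}
\|S\|\leq r(|S|-1)/2\quad\text{for all odd sets $S$ in $H$ with $|S|\leq L$.}
\end{equation}

We need two facts from matching theory; see \cite{LP} and \cite[Theorem 2.2.3]{Die}. By the Gallai--Edmonds theorem, every finite graph has a vertex set $Y$ such that all components of its complement are factor-critical (deleting any one vertex leaves a perfect matching), and $Y$ can be matched into distinct such components. By the Mendelsohn--Dulmage theorem, if two sets on opposite sides of a finite bipartite graph can each be covered by a matching, then one matching covers both.

\begin{lemma}\label{lem:matching}
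Let $L\geq 2k^t$. Given $H$ satisfying Lemma \ref{lem:contract}(1), we can compute a matching $M$ and $t$-separated sets $Z_0,\ldots,Z_{2s+1}$ whose union contains every vertex of degree $r$ not covered by $M$.
\end{lemma}

\begin{proof}
We first claim that every finite induced subgraph $J$ of $H$ has a matching whose uncovered vertices of $J$-degree $r$ are $t$-separated in $H$. Form an $r$-regular multigraph $\hat J$ from $J$ and a second copy of $J$, by joining each $v$ to its copy with $r-\deg_J(v)$ edges. Let $S$ be an odd set in $\hat J$ of size at most $L$, and let $S'\subset V(J)$ be the symmetric difference of its traces on the two copies. Then $S'$ is odd, so by \eqref{eq:small},
\[|\partial_{\hat J}S|\geq|\partial_JS'|+\sum_{v\in S'}(r-\deg_J(v))=r|S'|-2\|S'\|\geq r.\]

Take $Y$ for $\hat J$ as in the Gallai--Edmonds theorem. Components of $\hat J-Y$ with at most $L$ vertices send at least $r$ edges to $Y$, so by Hall's theorem they can be matched into $Y$. Hence one matching between $Y$ and the components covers both $Y$ and all these small components. By Lemma \ref{lem:haxell}, choose a vertex from each unmatched component so that the choices lying in $J$ are $t$-separated in $H$. By factor-criticality, some matching of $\hat J$ covers all other vertices. Its restriction to $J$ proves the claim.

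Now let $\lambda=2k^t$, start with $M=\emptyset$, and sweep. A cell $C\subset U_i$ applies the claim to the subgraph $J$ induced on $B(C,4\lambda+1)$. It gets a matching $N$, and puts the vertices of $J$-degree $r$ not covered by $N$ into $Z_{2i}$. Each $u\in C$ covered by $N$ but not by $M$ begins a path component $P_u$ of $M\triangle N$.

If $P_u$ has at most $4\lambda$ edges, replace $M$ by $N$ along it. This covers $u$. It can only uncover the far endpoint, which then has degree less than $r$ or lies in $Z_{2i}$.

For the longer paths, the initial pieces with $2\lambda$ edges are pairwise disjoint. By Lemma \ref{lem:haxell}, choose on each a vertex at one of the positions $2,4,\ldots,2\lambda$, so that the choices are $t$-separated, and put them into $Z_{2i+1}$. Replace $M$ by $N$ from $u$ to the chosen vertex. This covers $u$ and uncovers only the chosen vertex.

Thus from its own turn onward, each vertex of degree $r$ is covered or lies in some $Z_j$.
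\end{proof}

\subsection{The Algorithm}

It remains to put the pieces together. The point is that Lemma \ref{lem:cut} bounds the chains independently of the separation $t$.

\begin{proof}[Proof of Theorem \ref{thm:edge}]
We use induction on $k$. For $k=1$ there are no edges. Let $k\geq2$, and let $\ell$ be the bound for $r=k-1$. Let $\ell_0$ be the bound $\ell'$ which Lemma \ref{lem:cut} gives for it. For $i\leq 2s+1$ put
\[d_i=\rho(k,\ell_i),\qquad \ell_{i+1}=k^{d_i}\ell_i.\]
Then put $t=\max_i(2d_i+\ell_i)$ and $L=2k^t$.

Given a $k$-feasible $G$, compute $H$ by Lemma \ref{lem:contract}. It is $k$-feasible, since $q\leq k$. Compute $M$ and the $Z_i$ by Lemma \ref{lem:matching}. Each uncovered vertex of degree $r$ picks one of its edges. Let $H'$ be $H$ with $M$ and the picked edges removed, so $\Delta(H')\leq r-1$. Then $H'$ is $r$-feasible: odd sets of size at most $L$ are handled by \eqref{eq:small}, and larger ones have $\|S\|\leq(r-1)|S|/2\leq r(|S|-1)/2$.

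By induction and Section \ref{subsec:sweep}, we can color $H'$ with the colors $1,\ldots,r$ so that its chains have at most $\ell$ vertices. Give $M$ color $0$ and apply Lemma \ref{lem:cut}. Now only the picked edges are uncolored, and all chains have at most $\ell_0$ vertices.

For $i=0,\ldots,2s+1$, suppose all chains have at most $\ell_i$ vertices. For each $z\in Z_i$ whose picked edge is still uncolored, apply Corollary \ref{cor:local}(2) to the colored edges together with that edge. This colors it by a modification inside $B(z,d_i)$. By Lemma \ref{lem:sparse} we can make all these modifications at once, and afterward all chains have at most $\ell_{i+1}$ vertices.

At the end all of $H$ is colored. Extend the coloring into each contracted set by Lemma \ref{lem:contract}(2). Each chain of $G$ maps into a single chain of $H$, so it has at most $rL\ell_{2s+2}$ vertices.
\end{proof}

Finally, the number of colors cannot be lowered.

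\begin{prop}\label{prop:sharp}
Let $s\geq1$ and $2\leq\Delta\leq m\leq\lfloor3\Delta/2\rfloor$. Let $\Gamma$ be the class of $m$-edge colorable multigraphs of maximum degree at most $\Delta$, and $\Pi$ the problem of proper $k$-edge coloring. Then $(\Pi,\Gamma)\in\ASI_c(s)$ if and only if $k\geq\max\{\Delta+1,m\}$.
\end{prop}

\begin{proof}
Sufficiency is Theorem \ref{thm:main}. A triangle with $m$ edges spread as evenly as possible is in $\Gamma$, so $k\geq m$ is necessary. Manaster and Rosenstein \cite{MR} constructed highly computable $\Delta$-regular bipartite graphs with no computable perfect matching. These are in $\Gamma$ by K\H{o}nig's theorem and have no computable proper $\Delta$-edge coloring. So $k\geq\Delta+1$ is necessary by Theorem \ref{thm:transfer}.
\end{proof}

By Shannon's theorem, larger values of $m$ give no new classes. The term $\Delta+1$ is needed in the descriptive settings too. For even $\Delta$, take the graph of an irrational rotation of the circle and give each edge multiplicity $\Delta/2$. Then $\chi'=\Delta$, but it is well known that there is no Baire measurable or Lebesgue measurable perfect matching.

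\section{Further questions}\label{sec:questions}

We have not been able to remove hyperfiniteness from Corollary \ref{cor:main}(2). The main obstacle is Lemma \ref{lem:matching}, where each cell solves a matching problem of unbounded size.

\begin{question}
Is $\chi'_\mu(G)\leq\max\{\Delta(G)+1,\chi'(G)\}$ for every Borel multigraph $G$ and Borel probability measure $\mu$?
\end{question}

Theorem \ref{thm:edge} also says something about finite multigraphs: they have colorings with $\max\{\Delta+1,\chi'\}$ colors in which the size of every Kempe chain is bounded in terms of $\Delta$ alone. Since we used compactness in Corollary \ref{cor:local}, we get no reasonable bound.

\begin{question}
Can the size of the Kempe chains be bounded by a polynomial in $\Delta$?
\end{question}

\end{document}
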